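# Harer stability for Hurwitz spaces, and their integral Picard groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the integral homology of the Hurwitz space of connected, simply branched covers of degree $d$ and genus $g$ stabilizes in degrees up to about $2g/3$, independently of $d$. This is the range known for mapping class groups, and it has the slope conjectured by Ma. We deduce that the simple Hurwitz stack has no rational cohomology in degrees $0<i\le(2g-2)/3$. We also count degree $d$ function fields with squarefree discriminant, with error exponent $5/6+\epsilon$ over large finite fields. Finally, we compute the integral Picard groups of the Hurwitz stacks for all $d\ge6$ and $g\ge3$.

## 1. Introduction

Arsie and Vistoli [AV] computed the Picard groups of stacks of cyclic covers from explicit equations. They remarked that general covers of $\mathbb P^1$ "seem completely out of reach". No comparable parametrization of covers of degree greater than five is known. We show that the low-degree homology of their moduli spaces is nevertheless stable in a range depending only on the genus.

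Fix $d\ge2$ and $\sigma\in S_d$. The braid group $\mathrm{Br}_n$ acts on the set of $n$-tuples of transpositions that generate $S_d$ and have product $\sigma$. Let $\mathrm{Hur}_n(\sigma)$ be the corresponding covering space of the unordered configuration space $\mathrm{Conf}_n(\mathbb C)$. It parametrizes connected, simply branched covers of a disc, with numbered sheets at a boundary point and boundary monodromy $\sigma$. It is connected when nonempty [Kl]. The covers have genus $g$, where
$$2g=n-d+2-\#\{\text{cycles of }\sigma\}.$$
Adding a branch point with monodromy a transposition $\tau$ defines a map
$$s_\tau:\mathrm{Hur}_n(\sigma)\to\mathrm{Hur}_{n+1}(\tau\sigma).$$
Put $\varepsilon=1$ if the two letters of $\tau$ lie in different cycles of $\sigma$, and $\varepsilon=0$ otherwise.

**Theorem A.** *For every $d$, the map induced by $s_\tau$ on $H_i(-;\mathbb Z)$ is surjective if $3i\le2g+\varepsilon$, and bijective if $3i\le 2g+\varepsilon-3$.*

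Let $\mathcal H_{d,g}$ be the stack over $\mathbb C$ of degree $d$ maps from a smooth connected genus $g$ curve to an unparametrized smooth genus $0$ curve. Let $\mathcal H^s_{d,g}$ be its simply branched locus.

**Theorem B.** *Let $d\ge3$.*

1. *The map $H_i(\mathrm{Hur}_n(\sigma);\mathbb Q)\to H_i(\mathrm{Conf}_n(\mathbb C);\mathbb Q)$ is bijective for $3i\le2g-3$. If $\sigma$ is not a $d$-cycle, it is bijective for $3i\le2g-2$.*
2. *$H^i(\mathcal H^s_{d,g};\mathbb Q)=0$ for $0<i\le(2g-2)/3$.*
3. *Let $\mathbb F_q$ have characteristic greater than $d$, and let $n=2g+2d-2$. The number $N$ of isomorphism classes of geometrically connected, simply branched covers of $\mathbb P^1_{\mathbb F_q}$ of degree $d$ and genus $g$ satisfies*
$$|N-(q^n-q^{n-2})|\le (d(d-1))^n\,q^{(5n+2d-3)/6}.$$

In terms of the discriminant $X=q^n$, the error is $O_{d,q}(X^{5/6+\epsilon})$ once $q\ge d^{2/\epsilon}$. There is a power saving as soon as $q\ge d^{12}$.

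Taking the discriminant double cover defines a map $\delta:\mathcal H^s_{d,g}\to\mathcal H_{2,g+d-2}$ to the hyperelliptic stack of Arsie and Vistoli. Let $\lambda$ denote the determinant of the Hodge bundle.

**Theorem C.** *Let $d\ge6$ and $g\ge3$. Then $\operatorname{Pic}\mathcal H_{d,g}\cong\mathbb Z^2$, and*
$$\operatorname{Pic}\mathcal H^s_{d,g}=\langle\lambda-\delta^*\lambda\rangle\oplus\delta^*\operatorname{Pic}\mathcal H_{2,g+d-2}\cong\mathbb Z/12\oplus\mathbb Z/M,$$
*where $M=2(2g+2d-3)$ if $g+d$ is even, and $M=4(2g+2d-3)$ if $g+d$ is odd.*

### Previous results

* Ellenberg, Venkatesh and Westerland [EVW] proved rational stability under a hypothesis that holds for transpositions only when $d\le3$.
* Landesman and Levy [LL] proved integral stability for each fixed $d$, and computed the stable homology after inverting $d!$. Their range depends on $d$. For their application to $H^2$ they report a bound on $n$ somewhat larger than $2^{\binom d2}$.
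* Ma [Ma] obtained much better rational ranges, which still deteriorate with $d$. His error exponents for counting fields with squarefree discriminant are $0.886$, $0.917$ and $0.947$ for $d=5,6,7$. He conjectured slope $1/3$ in $n$, that is, slope $2/3$ in $g$ [Ma, Conjecture 1.11].
* Wen [Wen] proved the Picard rank conjecture $\operatorname{Pic}(\mathcal H^s_{d,g})\otimes\mathbb Q=0$, following the cases $d\le5$ [DP] and $d\ge g$ [Mul]. His proof controls rational homology in degrees one and two for $d\ge 6$ and $g\ge9$.
* The integral Picard groups were known for $d\le5$ [AV, BV, CL]. The groups in Theorem C agree with those found by Canning and Larson for $d=4,5$.

To my knowledge, no stable range independent of $d$ was known rationally in any degree $i\ge3$, or integrally in any degree $i\ge1$. The bound in Theorem B(2) is sharp for $i=1$. Indeed, $\operatorname{Pic}\mathcal H_{3,2}$ is finite [CL], so $\mathcal H^s_{3,2}$ has a nonconstant unit.

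### Method

We prove that a complex of arcs with prescribed monodromy is highly connected (Theorem 4.2). There are two main steps. The first eliminates the sheets one at a time, and shows that the complex of "vanishing arcs" is highly connected with a slope independent of $d$. The second attaches vanishing arcs to the boundary without losing connectivity.

Several ideas are borrowed. The spectral sequence in §3 is modelled on [EVW], and eliminating sheets was suggested by the normal forms for minimal factorizations used in [Bi]. The filtration by dual graphs adapts an argument of Harer [Ha]; see also [Wen, §3]. Tethers come from [HV], and the tree in Lemma 2.1 comes from [KLS]. Our final complex is an analogue of the disordered arc complex of [HVW].

Theorem A uses no earlier stability theorem. Theorems B and C use the stable homology computed in [LL].

## 2. Complexes of arcs

A *labelled disc* $D$ consists of:

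* a closed oriented disc with a boundary interval $J$, drawn horizontally;
* disjoint finite sets of interior points, called *branch points* and *punctures*;
* a $d$-sheeted cover $S\to D$, simply branched over each branch point and unbranched elsewhere, with its sheets over $J$ numbered $1,\dots,d$.

The surface $S$ may be disconnected. Punctures are only obstacles for arcs, and are not removed from $S$. Write $n=n(D)$ for the number of branch points and $g=g(D)$ for the sum of the genera of the components of $S$.

All arcs are embedded, with interiors avoiding the boundary, the branch points and the punctures. We use two kinds.

* A *spoke* joins $J$ to a branch point. Its *label* $(ab)$ is the monodromy around it. Its preimage contains an arc joining sheets $a$ and $b$ over $J$, called its *core*.
* A *vanishing arc* joins two distinct branch points and has trivial monodromy around it. Its preimage contains a circle, called its *core*.

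A *system* is an isotopy class of finite sets of pairwise disjoint arcs of these kinds. Endpoints may slide in $J$. The spokes of a system are ordered from left to right.

For a system $z$, form a labelled disc $D_z$ by slitting along its spokes and collapsing each of its vanishing arcs to a puncture. The new base interval is the part of $J$ to the right of all spokes of $z$. The new cover $S_z$ is obtained by cutting $S$ along the cores and capping both sides of each circular core. Call $z$ *nonseparating* if $S_z$ has as many components as $S$.

We use the standard fact that the space of representatives of a system is contractible (see [Gr]). In particular, systems containing $z$, with their other spokes to the right of those of $z$, correspond bijectively to systems in $D_z$.

A family of systems closed under deletion of arcs defines a chain complex of free abelian groups. A system of $k$ arcs has degree $k$, and the differential is the alternating sum of deletions. The empty system has degree zero, so this is the augmented simplicial chain complex shifted by one.

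For a chain complex $K$, put
$$h(K)=\inf\{i:H_i(K)\ne0\}.$$
Our shifts satisfy $h(K[k])=h(K)+k$. A lower bound for $h$ on all graded pieces of a finite filtration is also a lower bound for $h(K)$.

Let $A(D)$ be the complex of all systems of spokes. Hatcher and Wahl [HW, Proposition 7.2] prove that the complex of arcs from a boundary point to distinct points among $n$ marked points is $(n-2)$-connected, on any connected surface with boundary. Thus
$$h(A(D))\ge n(D).\tag{2.1}$$

The next lemma measures the effect of a puncture.

**Lemma 2.1.** *Let $\bar D$ be obtained from $D$ by forgetting a puncture $u$. Let $\bar K$ be a complex of systems in $\bar D$, and let $K$ consist of all systems in $D$ whose image lies in $\bar K$. Let $t$ be an arc from $J$ to $u$. Let $K_t\subset K$ consist of the systems disjoint from $t$ whose spokes lie to its right.*

*Then $K/K_t$ is a direct sum of copies of the complexes $\bar K_v$. Here $v$ ranges over the arcs of $\bar K$, and $\bar K_v$ is the quotient of $\bar K$ by the systems not containing $v$.*

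*Proof.* Let $\phi:K\to\bar K$ forget $u$. Slitting $D$ along $t$ gives a copy of $\bar D$, so $\phi$ restricts to an isomorphism $K_t\to\bar K$. Hence $K/K_t\cong\ker\phi$.

Let $\Sigma$ be the interior of $\bar D$ minus its branch points and punctures. Let $\tilde\Sigma$ be its universal cover, based over $u$. Fix a system $z$ of $\bar K$, with preimage $\tilde z\subset\tilde\Sigma$.

Consider the space of pairs $(z',u')$, where $z'$ represents $z$ and $u'\in\Sigma\setminus z'$. It fibres over the contractible space of representatives, so it is homotopy equivalent to $\Sigma\setminus z$. It also fibres over $\Sigma$. Its fibre over $u$ is therefore equivalent to the homotopy fibre of $\Sigma\setminus z\to\Sigma$, which is $\tilde\Sigma\setminus\tilde z$. Thus the systems of $K$ above $z$ correspond to the components of $\tilde\Sigma\setminus\tilde z$, compatibly with deletion of arcs.

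These components are the vertices of a tree whose edges are the components of $\tilde z$. The reduced $0$-chains of a tree are identified with its $1$-chains by the boundary map. So the part of $\ker\phi$ above $z$ is $\bigoplus_{v\in z}L_v$, where $L_v$ is free on the lifts of $v$, with a chosen coorientation. By contractibility, $L_v$ depends only on the isotopy class of $v$.

Deleting an arc $w$ collapses the edges above $w$. This kills $L_w$ and is the identity on the other summands. Hence $\ker\phi\cong\bigoplus_vL_v\otimes\bar K_v$. ∎

Let $x$ be a system of vanishing arcs. A *tether* for $\gamma\in x$ is a $(12)$-spoke $t$ that ends at an endpoint of $\gamma$ and is otherwise disjoint from $x$. In $D_x$ it becomes an arc from $J$ to a puncture. Slitting along this arc gives a labelled disc $D_{x\cup t}$, with one fewer puncture and the same cover as $D_x$.

**Lemma 2.2.** *Suppose the two sides of the core of $\gamma$ lie in the components of $S_x$ containing sheets $1$ and $2$, respectively. These components may coincide. Then $\gamma$ has a tether.*

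*Proof.* The monodromy group of $S_x$ is generated by transpositions, so it is the product of the symmetric groups on its orbits. Let $u$ be the puncture obtained from $\gamma$. There is therefore a path from $J$ to $u$, avoiding the branch points and the other punctures, along which sheets $1,2$ continue to the two caps. Any such path is homotopic to an embedded one: start from any embedded arc to $u$ and apply a point-pushing homeomorphism of $u$. This embedded path gives a tether. ∎

## 3. The complex of vanishing arcs

Let $V(D)$ be the complex of all systems of vanishing arcs.

**Proposition 3.1.** *For every labelled disc, $3h(V(D))\ge b_1(S)$.*

*Proof.* For $E\subset\{1,\dots,d\}$, let $W_E(D)$ be the complex of systems in which every spoke has both letters of its label in $E$. Vanishing arcs are unrestricted. We prove, for all $D$, that
$$3h(W_E(D))\ge n-d+|E|.\tag{3.1}$$
This suffices. If $E$ contains exactly one sheet from each component of $S$, then $W_E(D)=V(D)$. The right side of (3.1) is then $b_1(S)$, because $\chi(S)=d-n$.

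If $|E|=d$, filter by the number $k$ of vanishing arcs. The graded pieces are sums of complexes $A(D_x)[k]$. By (2.1) these have $h\ge k+(n-2k)\ge n/2$.

Now assume (3.1) for $E$, and let $E'=E\setminus\{e\}$ with $e\in E$. Put $W'=W_{E'}$ and $c=d-|E'|$.

Let $U(D)$ be the complex of systems in $W_E(D)$ whose spokes are coloured red or blue, subject to two conditions: all red spokes lie to the left of all blue spokes, and blue spokes have labels in $E'$.

First filter $U(D)$ by the number of blue spokes. A fixed blue system $y$ contributes $W_E$ of the disc slit along $y$, shifted by $|y|$. Here the base interval is taken to the left of $y$. By (3.1) for $E$,
$$3h(U(D))\ge n-c+1.\tag{3.2}$$

Filtering instead by the number of red spokes gives a spectral sequence
$$E^1_{p,q}=\bigoplus_{|y|=p}H_q(W'(D_y))\Longrightarrow H_{p+q}(U(D)),$$
where $y$ ranges over systems of spokes with labels in $E$. The differential $E^1_{1,q}\to E^1_{0,q}=H_q(W'(D))$ is the sum of the maps induced by inclusion.

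We prove by induction on $q$, for all $D$ at once, that $H_q(W'(D))=0$ when $3q<n-c$.

Suppose first only that $3q\le n-c$. Then $H_q(U(D))=0$ by (3.2). For $p\ge2$ we have $3(q-p+1)<(n-p)-c$, so $E^1_{p,q-p+1}=0$ by induction. Consequently $H_q(W'(D))$ is generated by the images of the groups $H_q(W'(D_\alpha))$, for spokes $\alpha$ with labels in $E$.

If $3q<n-c$, this argument applies both to $D$ and to each $D_\alpha$. Hence $H_q(W'(D))$ is generated by the images of the maps
$$H_q(W'(D_{\alpha\cup\beta}))\to H_q(W'(D)),\tag{3.3}$$
where $\alpha,\beta$ are disjoint spokes with labels in $E$.

Take a thin neighbourhood of the union of $\alpha$, $\beta$ and the segment of $J$ between them. It contains an arc $v$ allowed in $W'(D)$:

* If one of the two labels does not involve $e$, take that spoke.
* If both labels equal $(ea)$, the arc in the neighbourhood joining the two branch points is a vanishing arc.
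* If the labels are $(ea)$ and $(eb)$ with $a\ne b$, a Hurwitz move in the neighbourhood gives a spoke labelled $(ea)(eb)(ea)=(ab)$.

Systems in $D_{\alpha\cup\beta}$ may be regarded as systems in the complement of this neighbourhood. So $z\mapsto v\cup z$ is a null-homotopy of the inclusion, and (3.3) is zero. This completes both inductions. ∎

## 4. Nonseparating systems

Let $X(D)\subset V(D)$ be the complex of nonseparating systems of vanishing arcs. Put $\varepsilon(D)=1$ if sheets $1$ and $2$ over $J$ lie on different boundary circles of the same component of $S$. Otherwise put $\varepsilon(D)=0$.

A system that is nonseparating in $D_z$ is also nonseparating in $D$. So there are chain maps $X(D_z)\to X(D)$.

**Proposition 4.1.** *Let $D$ be any labelled disc.*

1. *$3h(X(D))\ge2g$.*
2. *If $\varepsilon(D)=1$ and $3i=2g$, then $H_i(X(D))$ is generated by the images of the groups $H_i(X(D_\alpha))$, where $\alpha$ ranges over $(12)$-spokes.*

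*Proof.* We use induction on $n$. A system $x$ of vanishing arcs has a dual graph, with a vertex for each component of $S_x$ and an edge for each arc. Deleting an arc contracts its edge.

Let $F_k\subset V(D)$ be spanned by the systems with at most $k$ edges that are not loops. Then $F_0=X(D)$, and
$$F_k/F_{k-1}=\bigoplus_xX(D_x)[k],$$
where $x$ ranges over systems of $k$ arcs whose dual graph has no loops. For $k\ge1$, such a system increases the number of components, so $g(D_x)\ge g-k+1$. By induction,
$$3h(F_k/F_{k-1})\ge2g+k+2\qquad(k\ge1).\tag{4.1}$$

If $3i<2g$, then $H_i(V(D))=0$ by Proposition 3.1, and $H_{i+1}(V(D)/F_0)=0$ by (4.1). This proves (1).

Under the hypotheses of (2), we have $b_1(S)\ge2g+1$. So again $H_i(V(D))=0$. Also $H_{i+1}(V(D)/F_1)=0$ by (4.1), whence $H_i(F_1)=0$. It follows that $H_i(X(D))$ is generated by the images of $H_i(X(D_\gamma))$, for separating vanishing arcs $\gamma$. Such an arc has $g(D_\gamma)=g$. There are two cases.

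Suppose sheets $1$ and $2$ lie in the same component of $S_\gamma$. Then $\varepsilon(D_\gamma)=1$. By induction, $H_i(X(D_\gamma))$ is generated by classes from the complexes $X(D_{\gamma\cup\alpha})$, with $\alpha$ a $(12)$-spoke. Their maps to $X(D)$ factor through $X(D_\alpha)$, as required.

Otherwise $\gamma$ separates sheet $1$ from sheet $2$, and has a tether $t$ by Lemma 2.2. Apply Lemma 2.1 to $K=X(D_\gamma)$. Each $\bar K_v$ has the form $X(D')[1]$ with $g(D')=g-1$. By (1), it has $3h\ge2g+1$. Therefore $H_i(K_t)\to H_i(K)$ is surjective. The map $K_t\to X(D)$ factors through $X(D_t)$, which proves (2). ∎

Now assume that $S$ is connected, and put
$$\mu=\mu(D)=2g(D)+\varepsilon(D).$$
Removing a nonseparating vanishing arc lowers $\mu$ by two. Removing a nonseparating $(12)$-spoke multiplies the boundary monodromy by $(12)$. It changes $(g,\varepsilon)$ from $(g,1)$ to $(g,0)$, or from $(g,0)$ to $(g-1,1)$. In either case it lowers $\mu$ by one.

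Let $Y(D)$ be the complex of nonseparating systems of $(12)$-spokes.

**Theorem 4.2.** *If $S$ is connected, then $3h(Y(D))\ge\mu(D)$.*

*Proof.* We use induction on $n$, allowing any number of punctures.

Define a larger complex $T$. Its generators are isotopy classes of collections $x\cup y$, where $x$ consists of vanishing arcs and $y$ of $(12)$-spokes, subject to two conditions:

* the arcs are disjoint, except that the leftmost spoke may be a tether for an arc of $x$;
* the cover over the complement of $x\cup y$ is connected.

These conditions are preserved by deletion. The degree is again the number of arcs. Both $X(D)$ and $Y(D)$ are subcomplexes of $T$. It suffices to prove
$$3h(T)\ge\mu,\qquad 3h(T/Y(D))\ge\mu+3.$$

*Step 1: the bound for $T$.* Filter $T/X(D)$ by the number of spokes. For each number of spokes, put the collections without a tether before those with one. The graded pieces are sums of complexes
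$$X(D_y)[|y|]\quad\text{and}\quad X(D_{y\cup\gamma})[|y|+1],$$
where in the second case the leftmost spoke of $y$ is a tether for $\gamma$.

Each of these has the form $X(D')[j]$, where $j\ge1$ and $D'$ has connected cover with $\mu(D')=\mu-j$. Since $2g(D')\ge\mu-j-1$, Proposition 4.1(1) gives
$$3h(X(D')[j])\ge\mu+2j-1>\mu.$$
Thus $H_i(X(D))\to H_i(T)$ is surjective for $3i<\mu$.

If $3i<2g$, its source vanishes. The only remaining case is $\varepsilon(D)=1$ and $3i=2g$. Then the source is generated by classes from $X(D_\alpha)$, for $(12)$-spokes $\alpha$, by Proposition 4.1(2). The core of $\alpha$ joins distinct boundary circles, so $\alpha$ is nonseparating. Hence $x\mapsto\alpha\cup x$ is a null-homotopy of $X(D_\alpha)\to T$. So $H_i(T)=0$ in this case too.

*Step 2: the bound for $T/Y(D)$.* Filter by the number $k\ge1$ of vanishing arcs. A fixed nonseparating system $x$ of $k$ vanishing arcs contributes $C_x[k]$, where
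$$C_x=\operatorname{Cone}\Big(\bigoplus_tY(D_{x\cup t})\to Y(D_x)\Big)$$
and $t$ ranges over the tethers for arcs of $x$. All the discs in this formula have invariant $\mu-2k$.

By Lemma 2.2 there is a tether $t_0$. Let $C'\subset C_x$ be the cone on the summand indexed by $t_0$. The quotient $C_x/C'$ is a sum of complexes $Y(D_{x\cup t})[1]$. By induction it has $3h\ge\mu-2k+3$.

The complex $C'$ is quasi-isomorphic to $K/K_{t_0}$ in Lemma 2.1, with $K=Y(D_x)$. Filter each summand $\bar K_v$ by the number of spokes to the left of $v$. Fixing $v$ and those spokes, say $m\ge1$ spokes in total, gives a piece $Y(D')[m]$ with $\mu(D')=\mu-2k-m$. By induction this piece has
$$3h\ge\mu-2k+2m\ge\mu-2k+2.$$
Therefore $3h(C_x[k])\ge\mu+k+2\ge\mu+3$, as required. ∎

## 5. Stability and its consequences

### Proof of Theorem A

Renumber the sheets so that $\tau=(12)$, and put $\mu=2g+\varepsilon$. For $j\in\mathbb Z$, set
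$$Z_{\mu+j}=\mathrm{Hur}_{n+j}(\tau^j\sigma),$$
understood to be empty if $n+j<0$. The covers parametrized by $Z_m$ have invariant $\mu(D)=m$.

Fix $m$, and let $b$ be the corresponding number of branch points. Each tuple $w$ defining $Z_m$ gives a labelled disc $D_w$ without punctures. The group $\mathrm{Br}_b$ acts on $\bigoplus_wY(D_w)$.

The braid group acts transitively on systems of $p$ spokes, with stabilizer $\mathrm{Br}_{b-p}$. The standard such system belongs to $Y(D_w)$ exactly when $w=(\tau,\dots,\tau,w')$, with $p$ copies of $\tau$ and with $w'$ generating $S_d$. Shapiro's lemma therefore identifies the equivariant homology spectral sequence as
$$E^1_{p,q}(m)=H_q(Z_{m-p}),\qquad p\ge0.$$
By Theorem 4.2 it converges to zero in the range $3(p+q)<m$.

The $p$ faces of the standard system differ by braids on the first $p$ strands. These braids fix $(\tau,\dots,\tau,w')$ and commute with $\mathrm{Br}_{b-p}$. So every face induces $s_\tau$ on homology. The differential $d^1$ leaving column $p$ is thus $s_\tau$ for odd $p$ and zero for even $p$.

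It follows that $E^2_{0,q}(m)$ and $E^2_{1,q}(m)$ are the cokernel and kernel of $H_q(Z_{m-1})\to H_q(Z_m)$, and that
$$E^2_{p,q}(m)=E^2_{p-2,q}(m-2)\qquad(p\ge2).\tag{5.1}$$

We claim that $E^2_{p,q}(m)=0$ whenever $3(p+q)<m$. Use induction on $q$. By (5.1) we may assume $p\le1$, so no higher differential leaves this position. For $r\ge2$, the source of an incoming $d^r$ is a subquotient of
$$E^2_{p+r,q-r+1}(m)=E^2_{p+r-2,q-r+1}(m-2).$$
This vanishes by induction, since $3(p+q-1)<m-2$. Hence $E^2_{p,q}(m)=E^\infty_{p,q}(m)=0$.

Taking $m=\mu+1$ and $p=0,1$ proves the theorem. ∎

### Proof of Theorem B

(1) Landesman and Levy [LL, Theorem 1.4.2] prove that, for fixed $d$ and $i$ and all sufficiently large $n$, the map from $\mathrm{Hur}_n(\sigma)$, when nonempty, to $\mathrm{Conf}_n(\mathbb C)$ is an isomorphism on $H_i(-;\mathbb Z[1/d!])$. For $n\ge2$, the space $\mathrm{Conf}_n(\mathbb C)$ has the rational homology of a circle, compatibly with stabilization. Now iterate $s_\tau$ and apply Theorem A. If $\sigma$ is not a $d$-cycle, choose $\tau$ with $\varepsilon=1$.

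(2) Let $n=2g+2d-2$. Let $H^\dagger_{d,g}$ parametrize simply branched covers of the fixed line $\mathbb P^1$, so that $\mathcal H^s_{d,g}=[H^\dagger_{d,g}/\mathrm{PGL}_2]$. For $d\ge3$ it is a finite étale cover of $\mathrm{Conf}_n(\mathbb P^1)$. Write the direct image of the constant sheaf $\mathbb Q$ as $\mathbb Q\oplus L$.

The configurations containing $\infty$ form a smooth divisor $\mathrm{Conf}_{n-1}(\mathbb C)$, with complement $\mathrm{Conf}_n(\mathbb C)$. The parts of $H^\dagger_{d,g}$ over these two strata are finitely covered by $\mathrm{Hur}_{n-1}((12))$ and $\mathrm{Hur}_n(1)$, both of genus $g$. By (1) and transfer, $L$ has no cohomology on either stratum for $3i\le2g-2$. The Gysin sequence gives
$$H^i(\mathrm{Conf}_n(\mathbb P^1);L)=0\qquad(3i\le2g-2).\tag{5.2}$$

The same vanishing holds in $\mathrm{PGL}_2$-equivariant cohomology. In this range, $\mathcal H^s_{d,g}$ therefore has the rational cohomology of $[M_{0,n}/S_n]$, which is that of a point [KL].

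(3) The Hurwitz scheme is finite étale over $\mathrm{Conf}_n(\mathbb P^1)$ over $\mathbb Z[1/d!]$ [Fu]. It is a fine moduli space, so $N=\#H^\dagger_{d,g}(\mathbb F_q)$. The ordered configuration space has a smooth compactification with relative normal crossings boundary. The comparison theorem [EVW, Proposition 7.7] then shows that the $\ell$-adic version of $L$ has the same Betti numbers over $\overline{\mathbb F}_q$ as over $\mathbb C$.

The space $\mathrm{Conf}_m(\mathbb C)$ has a cell model with $2^{m-1}$ cells, and $\operatorname{rank}L\le\binom d2^n$. By the Gysin sequence, the Betti numbers of $L$ sum to at most $(d(d-1))^n$.

In the trace formula, the constant sheaf contributes $\#\mathrm{Conf}_n(\mathbb P^1)(\mathbb F_q)=q^n-q^{n-2}$. By (5.2) and duality, $H_c^{2n-i}(L)$ vanishes unless $i\ge(2g-1)/3$. By Deligne's theorem, its Frobenius eigenvalues have absolute value at most
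$$q^{n-i/2}\le q^{n-(2g-1)/6}=q^{(5n+2d-3)/6}.$$
This proves the estimate. ∎

## 6. Integral Picard groups

In this section $d\ge6$, and homology has integer coefficients.

Let $\mathcal X$ be a smooth connected Deligne–Mumford stack of finite type over $\mathbb C$. The group $\mathcal O(\mathcal X)^*/\mathbb C^*$ injects into $H^1(\mathcal X;\mathbb Z)$, and Kummer theory gives an exact sequence
$$0\to(\mathcal O(\mathcal X)^*/\mathbb C^*)\otimes\mathbb Q/\mathbb Z\to\operatorname{Hom}(H_1(\mathcal X),\mathbb Q/\mathbb Z)\to(\operatorname{Pic}\mathcal X)_{\rm tors}\to0.\tag{6.1}$$

We write $\langle-,-\rangle$ for the Deligne pairing of line bundles on a family of curves. Mumford's relation [Mum] states that $\langle\omega,\omega\rangle=12\lambda$ in $\operatorname{Pic}\mathcal M_g$. On $\mathrm{Hur}_n(\sigma)$, the bundle $\lambda$ refers to the compactified covers.

A *collision loop* in $\mathrm{Hur}_n(\sigma)$ is a meridian of the locus where two branch points collide to give ramification of type $(3)$ or $(2,2)$. Its braid is the cube or the square of a half twist, respectively.

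**Lemma 6.1.** *Suppose $\mathrm{Hur}_n(\sigma)$ has genus $g\ge3$. Then:*

1. *$H_1(\mathrm{Hur}_n(\sigma))$ is generated by collision loops.*
2. *The map $H_1(\mathrm{Hur}_n(\sigma))\to H_1(\mathrm{Br}_n)=\mathbb Z$ is surjective, with kernel $\Theta\cong\mathbb Z/12$.*
3. *The class $c_1(\lambda)\in H^2(\mathrm{Hur}_n(\sigma);\mathbb Z)$ has order $12$.*

*Proof.* By Theorem A, all stabilization maps starting in genus at least three are isomorphisms on $H_1$. They are therefore also isomorphisms on the torsion of $H^2$. They carry collision loops to collision loops. They preserve $c_1(\lambda)$, because the symplectic vector bundle $H^1(C;\mathbb R)$ changes only by a trivial summand.

Any two of our spaces stabilize to $\mathrm{Hur}_m(1)$ for a common large $m$. There $c_1(\lambda)$ is torsion, by Theorem B(1). So it suffices to treat one space. Take $g=3$ and $\sigma$ a $d$-cycle, and call this space $H$.

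Let $\mathcal E$ be the stack of tuples $(C,p,dz,f)$. Here $(C,p)$ is a smooth pointed curve of genus three, $dz$ is a nonzero cotangent vector at $p$, and $f$ is a function regular away from $p$ with leading term $z^{-d}$ at $p$. For a given $f$, the $d$ choices of $dz$ correspond to the numberings of sheets with boundary monodromy $\sigma$. So $H$ is the open part of $\mathcal E$ where $f$ is simply branched over $\mathbb C$.

Since $d-1\ge2g-1$, the stack $\mathcal E$ is an affine bundle over the stack of triples $(C,p,dz)$. Its fundamental group is the mapping class group of a genus three surface with one boundary circle, which is perfect [FM, §5.1]. Thus $H_1(\mathcal E)=0$. Also, $\operatorname{Pic}\mathcal M_{3,1}$ is free on $\lambda$ and the cotangent class $\psi$ [AC]. Since $dz$ trivializes $\psi$, we get $\operatorname{Pic}\mathcal E=\mathbb Z\lambda$.

Locally, $\mathcal E$ is the product of the deformation spaces $w^e+a_{e-2}w^{e-2}+\dots+a_0$ of the ramification points over $\mathbb C$. So $\mathcal E\setminus H$ is the union of two divisors $\Delta_3$ and $\Delta_{2,2}$, whose generic points have the indicated ramification. Both are nonempty: a factorization of $\sigma$ of length $n=d+5$ can begin with any two prescribed transpositions.

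Since $H_1(\mathcal E)=0$, the meridians of these divisors generate $H_1(H)$. This proves (1). The meridians map to $3$ and $2$ in $H_1(\mathrm{Br}_n)$, which gives the surjectivity in (2).

If the boundary has $r$ irreducible components, there is an exact sequence
$$0\to\mathcal O(H)^*/\mathbb C^*\to\mathbb Z^r\to\mathbb Z\lambda\to\operatorname{Pic}H\to0.$$
By Theorem B(1), $b_1(H)=1$. Hence $r=2$, both divisors are irreducible, and $\mathcal O(H)^*/\mathbb C^*\cong\mathbb Z$.

Let $R$ be the zero divisor of $df$ in the universal curve. It is finite and flat over $\mathcal E$, is disjoint from $p$, and has class $\omega+(d+1)p$. The discriminant of $R\to\mathcal E$ vanishes exactly on $\Delta_3$. The local model $w^3+aw$ shows that it vanishes to order one. Therefore
$$[\Delta_3]=\langle R,\omega+R\rangle=2\langle R,\omega\rangle=2(12\lambda+(d+1)\psi)=24\lambda.$$

The discriminant of the monic polynomial of critical values is a function on $\mathcal E$ with divisor $3\Delta_3+2\Delta_{2,2}$. Hence $[\Delta_{2,2}]=-36\lambda$. So $\operatorname{Pic}H$ is cyclic of order $12$, generated by $\lambda$.

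By (6.1), $\operatorname{Hom}(H_1(H),\mathbb Q/\mathbb Z)$ is an extension of $\mathbb Z/12$ by $\mathbb Q/\mathbb Z$. Thus $H_1(H)\cong\mathbb Z\oplus\mathbb Z/12$, and $c_1$ identifies $\operatorname{Pic}H$ with the torsion of $H^2(H;\mathbb Z)$. This proves (2) and (3). ∎

### Proof of Theorem C

Put $n=2g+2d-2$, $\mathcal H^s=\mathcal H^s_{d,g}$ and $\mathcal H'=\mathcal H_{2,g+d-2}$. By [AV, Theorem 5.1], $\operatorname{Pic}\mathcal H'\cong\mathbb Z/M$.

*Step 1: first homology.* The covers unbranched at $\infty$ form the open part $[\mathrm{Hur}_n(1)/S_d]$ of $H^\dagger_{d,g}$. Call its fundamental group $\Gamma$. The corresponding group for double covers is $\Gamma'=\mathrm{Br}_n\times\mathbb Z/2$. Compare the exact sequence
$$H_1(\mathrm{Hur}_n(1))\to H_1(\Gamma)\to H_1(S_d)=\mathbb Z/2\to0$$
with $H_1(\Gamma')=\mathbb Z\oplus\mathbb Z/2$. By Lemma 6.1, the map $H_1(\Gamma)\to H_1(\Gamma')$ is surjective, and its kernel is the image of $\Theta$.

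We obtain $H_1(\mathcal H^s)$ from $H_1(\Gamma)$ by killing two classes. The first is the meridian of the irreducible divisor of covers branched at $\infty$. The second is the loop of rotations of $\mathbb C$, which generates $\pi_1(\mathrm{PGL}_2)$. The same description holds for $\mathcal H'$, and $\delta$ matches these classes. Hence
$$\Theta\to H_1(\mathcal H^s)\to H_1(\mathcal H')\to0\tag{6.2}$$
is exact.

The meridian at infinity has class $(\pm(2n-2),1)$ in $\mathbb Z\oplus\mathbb Z/2$. This is seen in the family $y^2=(1-sx)F(x)$, with $\deg F=n-1$, as $s$ circles zero: one branch point circles all the others, and the two points at infinity are exchanged. We draw two conclusions:

* $H_1(\mathrm{Hur}_n(1))\to H_1(\mathcal H^s)$ is surjective.
* $H_1(\mathcal H')$ is finite and generated by a half twist.

In particular, $H_1(\mathcal H^s)$ is finite.

*Step 2: an extension of Picard groups.* The group $\operatorname{Pic}\mathcal H^s$ is torsion [Wen]. This also follows from Theorem B(2) when $g\ge4$, and from [Mul] when $g=3$. By (6.1), the Picard groups of $\mathcal H^s$ and $\mathcal H'$ are therefore the character groups of their first homology groups.

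Put $\eta=\lambda-\delta^*\lambda$. The pullback of $\delta^*\lambda$ to $\mathrm{Hur}_n(1)$ is trivial, because it comes from $\mathrm{Conf}_n(\mathbb C)$, an open subset of affine space. So $c_1(\eta)$ has order $12$ there, by Lemma 6.1. Equivalently, the character of $\eta$ has order $12$ on $\Theta$. Dualizing (6.2) gives
$$0\to\operatorname{Pic}\mathcal H'\xrightarrow{\delta^*}\operatorname{Pic}\mathcal H^s\to\mathbb Z/12\to0,\tag{6.3}$$
with $\eta$ mapping to a generator.

*Step 3: the extension splits.* We show that $12\eta=0$. By (6.3), $12\eta$ comes from $\mathcal H'$. It is therefore enough to evaluate its character on the half twist about one vanishing arc. This is a loop in $\mathrm{Hur}_n(1)$ that maps to a generator of $H_1(\mathcal H')$.

Let $f:C\to P$ be the universal cover, and let $C'\to P$ be its discriminant cover. Their ramification divisors $R$ and $R'$ both map isomorphically to the branch divisor $B$. From $\omega_C=f^*\omega_P+R$ we obtain
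$$12\lambda=d\langle\omega_P,\omega_P\rangle+\mathrm{Nm}_B(\omega_P|_B)+\mathrm{Nm}_B(\omega_C|_R).$$
The first term vanishes, because $\operatorname{Pic}(B\mathrm{PGL}_2)=0$. Subtracting the same formula for $C'$ gives
$$12\eta=\mathrm{Nm}_B(\theta),\qquad\theta=\omega_C|_R\otimes(\omega_{C'}|_{R'})^{-1}.$$

Near a branch point, an ordering of the $d-2$ unramified sheets identifies $C'$ with the two ramified sheets of $C$. An odd permutation changes this identification by the covering involution. So $\theta$ is the line bundle associated with the sign local system of the unramified sheets.

During the half twist about a vanishing arc, two branch points are exchanged inside a fixed disc. The other $d-2$ sheets over this disc are constant, and so is the whole cover outside it. The norm of the sign local system therefore has trivial monodromy along this loop. Hence $12\eta=0$, which gives the stated decomposition of $\operatorname{Pic}\mathcal H^s$.

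*Step 4: the full Hurwitz stack.* The stack $\mathcal H_{d,g}$ is smooth, so $H_1(\mathcal H_{d,g})$ is a quotient of $H_1(\mathcal H^s)$. By Step 1 and Lemma 6.1, it is generated by collision loops. These bound discs in $\mathcal H_{d,g}$. Thus $H_1(\mathcal H_{d,g})=0$, and $\operatorname{Pic}\mathcal H_{d,g}$ is torsion-free by (6.1).

The complement of $\mathcal H^s$ consists of the two divisors of types $(3)$ and $(2,2)$, which are irreducible by [Kl]. Since $H_1(\mathcal H^s)$ is finite, $\mathcal H^s$ has only constant units. We get an exact sequence
$$0\to\mathbb Z^2\to\operatorname{Pic}\mathcal H_{d,g}\to\operatorname{Pic}\mathcal H^s\to0.$$
The last group is finite, so $\operatorname{Pic}\mathcal H_{d,g}\cong\mathbb Z^2$. ∎
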